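\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}

\title[Fundamental groups of the regular set]{Fundamental groups of the regular set of Ricci limit spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

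\maketitle
\begin{abstract}
Let $X$ be a non-collapsing Gromov--Hausdorff limit of complete $n$-manifolds with $|\mathrm{Ric}|\le n-1$. We prove that the local fundamental groups of the regular set of $X$ are finite, of order at most the reciprocal of the volume density. This strengthens the theorem of Sun, Wang and Zhang that their first Betti numbers vanish. Finiteness holds more generally for the complement of any closed set of codimension at least three in a non-collapsing $\RCD(K,n)$ space. Our second result is that, when the space is compact, every cover of such a complement completes to an $\RCD(K,n)$ space.
\end{abstract}

\section{Introduction}

This paper is about loops in the regular set of a Ricci limit space. Consider complete Riemannian $n$-manifolds, $n\ge 4$, with
\begin{equation}\label{setting}
|\mathrm{Ric}_{M_i}|\le n-1,\qquad \vol(B_1(p_i))\ge v>0,\qquad (M_i,p_i)\overset{GH}\longrightarrow (X,p).
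\end{equation}
By the work of Anderson \cite{And1} and Cheeger--Colding \cite{CC1}, the regular set $\cR\subset X$ is an open manifold with a $C^{1,\alpha}$ metric. Cheeger and Naber \cite{CN} proved that the singular set $\cS=X\setminus\cR$ has Hausdorff dimension at most $n-4$. Small loops in $X$ are well understood. Pan and Wei \cite{PanWei} showed that $X$ is semi-locally simply connected. This was extended to limits with Ricci bounded covering geometry by Pan and Wang \cite{PanWang}, and to all Ricci limit spaces and $\RCD$ spaces by Wang \cite{Wang1,Wang2}.

These results do not control loops in $\cR$, because a null-homotopy may have to cross $\cS$. This already happens in $\R^4/\{\pm1\}$. Sun, Wang and Zhang \cite{SWZ} proved that the local first Betti number of $\cR$ vanishes. Their theorem leaves open whether the local fundamental group of $\cR$ is finite. The algebraic counterpart of this question is Koll\'ar's conjecture on log terminal singularities. It was proved by Braun \cite{Braun}, and Xu and Zhuang \cite{XZ} bounded the order of the group in terms of the normalized volume. Their methods are algebraic and do not apply to general Einstein metrics.

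We answer the Riemannian question. Write $\Theta(x)=\lim_{r\to0}\cH^n(B_r(x))/\omega_nr^n$ for the volume density at $x$, where $\omega_n$ is the volume of the unit ball of $\R^n$.

\begin{thm}\label{main}
Let $(X,p)$ be as in \eqref{setting}.\\
(1) There are $\delta>0$ and $N$, depending only on $n$ and $v$, such that for all $r\in(0,1]$ the image of
$$\pi_1(B_{\delta r}(p)\cap\cR)\to\pi_1(B_r(p)\cap\cR)$$
has at most $N$ elements.\\
(2) For any $x\in X$ and $r>0$, there is $t>0$ such that the image of
$$\pi_1(B_t(x)\cap\cR)\to\pi_1(B_r(x)\cap\cR)$$
has at most $1/\Theta(x)$ elements.
\end{thm}

The sets $B_r(x)\cap\cR$ are path connected, so the base points do not matter. The bound in (2) is attained at the vertex of $\R^4/\{\pm1\}$, the blow-down of the Eguchi--Hanson metric. It shows in particular that small loops in $\cR$ near a point with $\Theta>1/2$ are contractible in $\cR$.

The upper Ricci bound enters part (1) only through the size of $\cS$. What we prove is the following.

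\begin{thm}\label{local}
Given $n\ge3$ and $v>0$, there are $\delta>0$ and $N$ with the following property. Let $(X,d,\cH^n)$ be an $\RCD(-(n-1),n)$ space with $\cH^n(B_1(p))\ge v$, and let $S\subset X$ be a closed set of Hausdorff dimension at most $n-3$. Then the image of
$$\pi_1(B_\delta(p)\setminus S)\to\pi_1(B_1(p)\setminus S)$$
has at most $N$ elements.
\end{thm}

Here $X\setminus S$ need not be a manifold. The pair $\R^{n-2}\subset\R^n$ shows that $n-3$ cannot be replaced by $n-2$.

Our setting resembles that of Pan and Wang \cite{PanWang}. They pass to the incomplete universal cover of a ball and keep only the deck transformations of small displacement, which form a pseudo-group. They rebuild a group and a space from the limit pseudo-group, and find that the action is locally induced from a compact group acting on a slice. We use their rebuilding construction in Section 6. For Theorem \ref{local}, we work on the universal cover of $B_1(p)\setminus S$. The difficulty is that this cover is also incomplete along $S$. Volume comparison is not available on it, and a priori an arbitrarily small ball may contain infinitely many points of one orbit.

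To get around this, we do the analysis on $X$. Given a harmonic function $f$ on the cover, we take the $\ell^2$-norm of $\nabla f$ along each fiber. This is a function on $X$, and a power of it less than one is a subsolution away from $S$. Since the power is less than one, a set of codimension three is removable, and so $f$ is Lipschitz. Applying this to a Green potential, we bound the number of elements in the pseudo-group. It follows that the shortest elements generate a finite group, which acts on a slice.

Our second result says that the curvature bound survives on the whole cover.

\begin{thm}\label{cover}
Let $(X,d,\cH^n)$ be a compact $\RCD(K,n)$ space, $n\ge3$, and let $S\subset X$ be a closed set of Hausdorff dimension at most $n-3$. Let $\hat U$ be any connected cover of $X\setminus S$, with the lifted length metric. Then the metric completion of $\hat U$, with the measure $\cH^n$, is an $\RCD(K,n)$ space.
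\end{thm}

\begin{cor}\label{global}
Let $X$ and $S$ be as in Theorem \ref{cover}.\\
(1) If $K=n-1$, then $|\pi_1(X\setminus S)|\le\vol(\mathbb{S}^n)/\cH^n(X)$.\\
(2) If $K=0$, then $\pi_1(X\setminus S)$ is virtually abelian.\\
(3) The group $\pi_1(X\setminus S)$ is finitely presented. Given $n,K,D,v$, only finitely many isomorphism types occur with $\mathrm{diam}(X)\le D$ and $\cH^n(X)\ge v$.
\end{cor}

For $S=\emptyset$ and smooth $X$, these are the theorems of Myers and Bishop, Cheeger--Gromoll \cite{CG} and Anderson \cite{And2}. Corollary \ref{global} applies to the regular set of every compact limit \eqref{setting}. For instance, a compact non-collapsing limit of Ricci-flat manifolds has a regular set with virtually abelian fundamental group. For polarized K\"ahler limits, this set is the smooth locus of a projective variety \cite{DS}.

Several of our tools are classical. Taking fiberwise norms is Kato's inequality for flat bundles; compare \cite{HSU}. The subharmonicity of $|\nabla f|^{(n-2)/(n-1)}$ goes back to Stein--Weiss \cite{SW} and Yau \cite{Yau}. Our removability argument is in the spirit of Harvey--Polking \cite{HP}. Lemma \ref{green} is a local, non-sharp form of Colding's gradient estimate for the Green function \cite{Col}. Honda \cite{Honda} and Honda--Sun \cite{HS} use cut-off functions to give criteria for a space that is smooth off a small set to be $\RCD$. Those criteria assume compactness or doubling properties that are not known in advance for our covers.

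Section 2 collects facts on $\RCD$ spaces and fixes notation for covers. Section 3 contains the gradient estimate, and Section 4 uses it to bound the pseudo-group and prove Theorem \ref{local}. Theorem \ref{cover} is proved in Section 5. In Section 6 we recover the fundamental group from the pseudo-group and prove Corollary \ref{global}. Section 7 completes the proof of Theorem \ref{main}.

\tableofcontents

\section{Preliminaries}

\subsection{$\RCD$ spaces}

Let $(X,d)$ be a complete separable metric space, and let $\m$ be a Borel measure of full support with $\m(B_R(x))\le Ce^{CR^2}$ for some $x$ and $C$ and all $R$. We use the following characterization \cite{AGS,EKS,CM,Li}. The space is $\RCD(K,n)$ if and only if $W^{1,2}(X)$ is a Hilbert space, every $f\in W^{1,2}(X)$ with $|\nabla f|\le1$ has a $1$-Lipschitz representative, and
\begin{equation}\label{BE}
\frac12\int|\nabla f|^2\Delta\varphi\ \ge\ \int\varphi\Big(\frac{(\Delta f)^2}{n}+\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2\Big)
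\end{equation}
for all $f\in D(\Delta)$ with $\Delta f\in W^{1,2}$ and all bounded $\varphi\ge0$ in $D(\Delta)$ with $\Delta\varphi\in L^\infty$. We always take $\m=\cH^n$ and $n\ge3$. The limits \eqref{setting} are spaces of this kind, with $K=-(n-1)$.

For an open set $\Omega$ and $h\in L^1_\loc(\Omega)$, we write $\Delta w\ge h$ in $\Omega$ if $w\in W^{1,2}_\loc(\Omega)$ and
$$-\int\langle\nabla w,\nabla\varphi\rangle\ge\int h\varphi\qquad\text{for all }0\le\varphi\in\Lip_c(\Omega).$$
This is a local condition. It extends to bounded $\varphi\ge0$ in $W^{1,2}$ with compact support in $\Omega$. We write $(w)_B$ for the mean of $w$ over $B$. Suprema and infima are essential ones.

We need the following known facts. Until the end of Section 4 we assume $K=-(n-1)$, except in (A) and (D) where $K$ is displayed.

\smallskip
(A) \emph{Volume and Sobolev inequalities} \cite{DPG,Raj,HK}. The space $X$ is proper and geodesic. It satisfies the Bishop--Gromov inequality and a local Poincar\'e inequality. Moreover, $\m(B_r(x))\le V_{K,n}(r)$, the volume of the $r$-ball in the model space. Suppose that $K=-(n-1)$ and $\m(B_1(p))\ge v$. Then $\m(B_r(x))$ is comparable to $r^n$ for $x\in B_1(p)$ and $r\le1$, with constants depending on $n,v$. There is $r_0(n,v)\in(0,1/10)$ such that $\m(B_{8r_0}(p))<v$ and
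\begin{equation}\label{sob}
\|\varphi\|_{2n/(n-2)}\le C(n,v)\|\nabla\varphi\|_2\qquad\text{for }\varphi\in W^{1,2}_0(B_{8r_0}(p)).
\end{equation}
(The usual Sobolev inequality has an extra term $\|\varphi\|_2$. H\"older's inequality absorbs it when $r_0$ is small.)

\smallskip
(B) \emph{Moser's estimates}; see for example \cite{BB}. Let $r\le1$ and $w\ge0$. If $\Delta w\ge-\Lambda w-h$ in $B_{2r}(x)$, with constants $\Lambda,h\ge0$, then
$$\sup_{B_r(x)}w\le C(n,\Lambda)\big((w)_{B_{2r}(x)}+r^2h\big).$$
There are $s>0$ and $\tau\ge2$, depending on $n$, such that if $\Delta w\le0$ in $B_{\tau r}(x)$, then $(w^s)_{B_r(x)}^{1/s}\le C(n)\inf_{B_r(x)}w$.

\smallskip
(C) \emph{Lipschitz estimates} \cite{Jiang,MN,AMS}. Let $r\le1$. If $f$ and $\Delta f$ are bounded on $B_{2r}(x)$, then $f$ is locally Lipschitz there, and
$$\sup_{B_r(x)}|\nabla f|\le C(n)\big(r^{-1}\sup_{B_{2r}(x)}|f|+r\sup_{B_{2r}(x)}|\Delta f|\big).$$
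There is $\psi\in\Lip_c(B_{2r}(x))$ with $0\le\psi\le1$, $\psi=1$ on $B_r(x)$ and $|\Delta\psi|\le C(n)r^{-2}$. A Sobolev function with $|\nabla f|\le L$ on an open set is locally $L$-Lipschitz there.

\smallskip
(D) \emph{Bochner's inequality} \cite{Sav,Gig2,Han}. Suppose that $f$ and $\Delta f$ are locally bounded in $\Omega$ and that $\Delta f\in W^{1,2}_\loc(\Omega)$. Then $|\nabla f|^2\in W^{1,2}_\loc(\Omega)$, and
$$\nabla|\nabla f|^2=2\Hess f(\nabla f,\cdot),\qquad\operatorname{tr}\Hess f=\Delta f,$$
$$\tfrac12\Delta|\nabla f|^2\ge|\Hess f|^2+\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2.$$
At almost every point, $\Hess f$ is a symmetric form on an $n$-dimensional Euclidean space. The references state this for test functions. By (C), $f$ becomes a test function after multiplication by a cut-off function of \cite{AMS}.

\smallskip
(E) \emph{Paths and loops.} Every ball in $X$ contains a concentric ball whose loops are contractible in the larger one \cite{Wang2}. So connected open subsets of $X$ have simply connected covers. If $S$ is closed and $\cH^{n-1}(S)=0$, then any $x,y\notin S$ are joined in $X\setminus S$ by paths of length arbitrarily close to $d(x,y)$; see \cite{CC2} and \cite[Appendix A]{KM}. Joining points to a point near the center, we see that each $B_r(x)\setminus S$ is path connected.

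\subsection{Cut-off functions}

From now on, $S\subset X$ is closed and has Hausdorff dimension at most $n-3$. We put
$$\sigma=1-\frac1n,\qquad\text{so that}\qquad\cH^{n-2-\sigma}(S)=0.$$

\begin{lem}\label{cutoff}
Let $A\subset X$ be compact. There are Lipschitz functions $\chi_j:X\to[0,1]$ with the following properties.\\
(1) Each $\chi_j$ vanishes near $S\cap A$. On any compact subset of $X\setminus S$, $\chi_j=1$ for $j$ large.\\
(2) If $w\ge0$ and $\int_{B_r(x)}w\le Cr^{n-\sigma}$ for all $x\in A$ and all small $r$, then $\int w|\nabla\chi_j|^2\to0$. In particular, this holds for bounded $w$.
\end{lem}

\begin{proof}
Cover $S\cap A$ by finitely many balls $B_{r_i}(x_i)$, with $x_i\in S\cap A$, $r_i<1/j$ and $\sum r_i^{n-2-\sigma}<1/j$. Let $\chi_j$ be the minimum of $1$ and the functions $(d(x_i,\cdot)/r_i-1)_+$. Then (1) holds, and
$$\int w|\nabla\chi_j|^2\le\sum_i r_i^{-2}\int_{B_{2r_i}(x_i)}w\le 2^nC/j.\qedhere$$
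\end{proof}

\begin{lem}\label{capacity}
Let $w\in W^{1,2}_\loc(\Omega\setminus S)$, with $w,|\nabla w|\in L^2_\loc(\Omega)$. Then $w\in W^{1,2}_\loc(\Omega)$. If $\Delta w\ge h$ in $\Omega\setminus S$ and $h\in L^1_\loc(\Omega)$, then $\Delta w\ge h$ in $\Omega$.
\end{lem}

\begin{proof}
Let $\psi\in\Lip_c(\Omega)$, and apply Lemma \ref{cutoff} to its support. Let $T_kw$ be the truncation of $w$ at the levels $\pm k$. The functions $\chi_j\psi T_kw$ converge to $\psi w$ in the $W^{1,2}$-norm if we let $j\to\infty$ and then $k\to\infty$. For the second claim, take $\psi\ge0$, test with $\chi_j\psi$, and use $\|\nabla\chi_j\|_2\to0$.
\end{proof}

\subsection{Covers and path liftings}

Let $\Omega\subset X$ be open, and let $\pi:\hat U\to\Omega\setminus S$ be a covering with countable fibers. We allow $\hat U$ to be disconnected. We lift lengths and the measure to $\hat U$, and write $\hat d$ for the length metric on each component. Then $\pi$ is a local isomorphism of metric measure spaces, so the local statements above hold on $\hat U$. A connected cover is a connected locally compact metric space. Hence it is separable, and its fibers are countable.

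For a function $f$ on $\hat U$, define functions on $\Omega\setminus S$ by
$$|f|_\pi(x)=\Big(\sum_{\pi(y)=x}f(y)^2\Big)^{1/2},\qquad|\nabla f|_\pi(x)=\Big(\sum_{\pi(y)=x}|\nabla f|(y)^2\Big)^{1/2}.$$
They have the same $L^2$-norms as $f$ and $|\nabla f|$. Over an evenly covered ball, we regard $f$ as a countable family $(f_\alpha)$ of functions on the ball.

\begin{lem}\label{cacc}
Let $0\le\eta\in\Lip_c(\Omega\setminus S)$. If $f\in L^2(\hat U)$ and $\Delta f=g\in L^2(\hat U)$, then
$$\int\eta^2|\nabla f|_\pi^2\le4\int|\nabla\eta|^2|f|_\pi^2+2\int\eta^2|f|_\pi|g|_\pi.$$
If $f\in L^2(\hat U)$, $f\ge0$ and $\Delta f\ge0$, then the same holds without the last term.
\end{lem}

\begin{proof}
Write $\eta$ as a finite sum of nonnegative Lipschitz functions supported in evenly covered balls. Lift each summand to the first $k$ sheets over its ball, and add the lifts. This gives $\eta_k\in\Lip_c(\hat U)$ with $0\le\eta_k\le\eta\circ\pi$ and uniformly bounded gradients. On any compact set, $\eta_k=\eta\circ\pi$ for $k$ large. Testing with $\eta_k^2f$ gives
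$$\int\eta_k^2|\nabla f|^2\le4\int|\nabla\eta_k|^2f^2+2\int\eta_k^2|fg|,$$
where the last term is absent in the second case. Now let $k\to\infty$.
\end{proof}

\begin{lem}\label{chain}
Let $B_{6s}(p)\subset\Omega$ and $y\in B_s(p)\setminus S$. Suppose that two points of $\pi^{-1}(y)$ are joined by a path lying over $B_s(p)$. Then they are the ends of a finite sequence in $\pi^{-1}(y)$ whose consecutive points are joined by paths of length less than $5s$.
\end{lem}

\begin{proof}
Choose finitely many points along the path, including its ends, so that consecutive ones are joined by paths of length less than $s$. By (E), the image of each point is joined to $y$ in $\Omega\setminus S$ by a path of length less than $2s$. Lift these paths, using constant paths at the two ends.
\end{proof}

\section{Gradient estimates on covers}

Let $\pi:\hat U\to\Omega\setminus S$ be as in Section 2.3. We first bound the fiberwise norm of a function, and then that of its gradient.

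\begin{lem}\label{kato}
Suppose that $f$, $|\nabla f|$ and $g=\Delta f$ belong to $L^2(\hat U)$. Then $a=|f|_\pi$ belongs to $W^{1,2}_\loc(\Omega)$, and
$$|\nabla a|\le|\nabla f|_\pi,\qquad\Delta a\ge-|g|_\pi\quad\text{in }\Omega.$$
\end{lem}

\begin{proof}
Work over an evenly covered ball, and put
$$a_k=\Big(k^{-1}+\sum_{\alpha\le k}f_\alpha^2\Big)^{1/2},\qquad u_k=\Big(\sum_{\alpha\le k}|\nabla f_\alpha|^2\Big)^{1/2}.$$
Then $|\nabla a_k|\le u_k$. For a Lipschitz $\varphi\ge0$ with compact support in the ball, test the equation of $f_\alpha$ with $\varphi f_\alpha/a_k$ and sum over $\alpha\le k$. We get
$$\int\langle\nabla a_k,\nabla\varphi\rangle+\int\varphi\,\frac{u_k^2-|\nabla a_k|^2}{a_k}=-\int\frac{\varphi}{a_k}\sum_{\alpha\le k}f_\alpha g_\alpha\le\int\varphi|g|_\pi.$$
The second integral is nonnegative, and $a_k\to a$ weakly in $W^{1,2}$. This proves the claims in $\Omega\setminus S$. Lemma \ref{capacity} extends them to $\Omega$.
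\end{proof}

\begin{lem}\label{refined}
Let $f_1,\dots,f_k$ be functions as in {\rm(D)}, and put
$$\xi=\Big(1+\sum|\nabla f_\alpha|^2\Big)^{1/2},\qquad H=\Big(\sum|\Hess f_\alpha|^2\Big)^{1/2}.$$
Then
\begin{equation}\label{r1}
|\nabla\xi|\le\sqrt{\frac{n-1}{n}}\,H+\frac1n\Big(\sum(\Delta f_\alpha)^2\Big)^{1/2},
\end{equation}
and for $0<s<1$,
\begin{equation}\label{r2}
\Delta\xi^s\ge s\xi^{s-2}\Big(H^2-(2-s)|\nabla\xi|^2+\sum\langle\nabla f_\alpha,\nabla\Delta f_\alpha\rangle-(n-1)(\xi^2-1)\Big).
\end{equation}
In particular, if the $f_\alpha$ are harmonic and $s=\frac{n-2}{n-1}$, then $\Delta\xi^s\ge-(n-2)\xi^s$.
\end{lem}

\begin{proof}
We have $\xi\nabla\xi=\sum\Hess f_\alpha(\nabla f_\alpha,\cdot)$. So $|\nabla\xi|^2$ is at most the sum of the squared operator norms of the $\Hess f_\alpha$. By splitting off the trace, a symmetric $n\times n$ matrix $T$ has operator norm at most $\sqrt{(n-1)/n}\,|T|+|\operatorname{tr}T|/n$. This gives \eqref{r1}. For \eqref{r2}, add the Bochner inequalities and test with $s\xi^{s-2}\varphi$. The last claim follows because $2-s=n/(n-1)$ for that exponent.
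\end{proof}

\begin{prop}\label{gradient}
Suppose that $f,|\nabla f|\in L^2(\hat U)$, that $\Delta f=g\in W^{1,2}_\loc(\hat U)$, and that for some constant $\Lambda$,
$$|g|_\pi\le\Lambda|f|_\pi,\qquad|\nabla g|_\pi\le\Lambda|\nabla f|_\pi.$$
Then $|f|_\pi$ and $|\nabla f|_\pi$ are bounded on compact subsets of $\Omega$.

If $f$ is harmonic, $r\le1/2$ and $\bar B_{2r}(x)\subset\Omega$, then
\begin{equation}\label{g1}
\sup_{B_r(x)}|\nabla f|_\pi^2\le C(n)\big(|\nabla f|_\pi^2\big)_{B_{2r}(x)}.
\end{equation}
If moreover $\bar B_{4r}(x)\subset\Omega$, then
\begin{equation}\label{g2}
\sup_{B_r(x)}|\nabla f|_\pi\le C(n)r^{-1}\sup_{B_{4r}(x)}|f|_\pi.
\end{equation}
\end{prop}

\begin{proof}
Write $a=|f|_\pi$, $u=|\nabla f|_\pi$ and $w=(1+u^2)^{\sigma/2}$. Note that $1\le w\le1+u$. Fix an open set $\Omega'\Subset\Omega$, and let $\chi_j$ be given by Lemma \ref{cutoff} for its closure.

\emph{Step 1: the growth of $w$.} Lemma \ref{kato} gives $\Delta a\ge-\Lambda a$ in $\Omega$. So $a$ is locally bounded, by (B). Apply Lemma \ref{cacc} with $\eta=\chi_j\psi$, where $0\le\psi\in\Lip_c(\Omega')$, and let $j\to\infty$. This gives
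\begin{equation}\label{energy}
\int\psi^2u^2\le\int(8|\nabla\psi|^2+2\Lambda\psi^2)a^2.
\end{equation}
Since $\Omega'$ is arbitrary, \eqref{energy} holds for all $0\le\psi\in\Lip_c(\Omega)$. Hence $\int_{B_r(x)}u^2\le Cr^{n-2}$ for $x\in\overline{\Omega'}$ and small $r$, where $C$ may depend on $f$ and $\Omega'$. By H\"older's inequality,
\begin{equation}\label{morrey}
\int_{B_r(x)}w\le\m(B_r(x))^{1-\sigma/2}\Big(\int_{B_r(x)}(1+u^2)\Big)^{\sigma/2}\le Cr^{n-\sigma}.
\end{equation}

\emph{Step 2: an inequality away from $S$.} We claim that
\begin{equation}\label{gain}
\Delta w\ge c\,\frac{|\nabla w|^2}{w}-C_1w\qquad\text{in }\Omega'\setminus S,
\end{equation}
where $c=c(n)>0$ and $C_1=C(n)\Lambda^2\sup_{\Omega'}a^2+\Lambda+n-1$.

Work over an evenly covered ball in $\Omega'\setminus S$. Each $f_\alpha$ satisfies the hypotheses of (D), since $|f_\alpha|\le a$ and $|g_\alpha|\le\Lambda a$. Form $\xi_k$ and $H_k$ from the first $k$ sheets as in Lemma \ref{refined}, and put $u_k^2=\xi_k^2-1$ and $w_k=\xi_k^\sigma$. Because
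$$(2-\sigma)\frac{n-1}{n}=1-\frac1{n^2}<1,$$
inequality \eqref{r1} gives $(2-\sigma+c)|\nabla\xi_k|^2\le H_k^2+C(n)\Lambda^2a^2$ for some $c(n)>0$. Then \eqref{r2} yields
$$\Delta w_k\ge c\,\frac{|\nabla w_k|^2}{w_k}-h_k,\qquad h_k=\xi_k^{\sigma-2}\big(C(n)\Lambda^2a^2+\Lambda u_ku+(n-1)u_k^2\big).$$
We have $h_k\le C(n)\Lambda^2a^2+(\Lambda+n-1)u\in L^2$, and the pointwise limit of $h_k$ is at most $C_1w$. Testing with $\eta^2w_k$, for a cut-off function $\eta$ in the ball, gives
$$\int\eta^2|\nabla w_k|^2\le4\int|\nabla\eta|^2w^2+2\int\eta^2wh_k.$$
So $w_k\to w$ and $\sqrt{w_k}\to\sqrt w$ weakly in $W^{1,2}_\loc$. Since $|\nabla w_k|^2/w_k=4|\nabla\sqrt{w_k}|^2$, lower semicontinuity gives \eqref{gain}.

\emph{Step 3: removing $S$.} Let $0\le\psi\in\Lip_c(\Omega')$, $\eta=\chi_j\psi$ and $T_lw=\min\{w,l\}$. Test \eqref{gain} with $\eta^2T_lw$, and discard the term $-\int\eta^2\langle\nabla w,\nabla T_lw\rangle\le0$. We obtain
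$$c\int\eta^2\frac{T_lw}{w}|\nabla w|^2\le2\int\eta|\nabla\eta|\,T_lw\,|\nabla w|+C_1\int\eta^2w\,T_lw.$$
By the Cauchy--Schwarz inequality,
$$\int\eta^2\frac{T_lw}{w}|\nabla w|^2\le C\int(|\nabla\eta|^2+\eta^2)\,w\,T_lw,$$
with $C$ independent of $j$ and $l$. For fixed $l$, the term that contains $\nabla\chi_j$ is at most a constant times $l\int w|\nabla\chi_j|^2$. It tends to zero by \eqref{morrey} and Lemma \ref{cutoff}. Letting $j\to\infty$ and then $l\to\infty$, we find
$$\int\psi^2|\nabla w|^2\le C\int(|\nabla\psi|^2+\psi^2)w^2<\infty.$$
Now Lemma \ref{capacity} shows that $\Delta w\ge-C_1w$ in all of $\Omega'$. By (B), $w$ is locally bounded, and so is $u$.

If $f$ is harmonic, we may take $\Lambda=0$ and $C_1=n-1$. Then (B) and H\"older's inequality give $\sup_{B_r(x)}(1+u^2)\le C(n)(1+u^2)_{B_{2r}(x)}$. Apply this to $\lambda f$ and let $\lambda\to\infty$ to get \eqref{g1}. Combining \eqref{g1} with \eqref{energy} gives \eqref{g2}.
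\end{proof}

\section{The pseudo-group of short loops}

Let $X$, $p$ and $S$ be as in Theorem \ref{local}. Let $\pi:\hat U\to B_1(p)\setminus S$ be the universal cover, with deck group $\Gamma$. For $\hat y\in\hat U$, consider the pseudo-group
$$G(r,\hat y)=\{\gamma\in\Gamma\mid\hat d(\gamma\hat y,\hat y)\le r\}.$$
We will bound its size with a function that is large on every point of $G(r,\hat y)\hat y$ but has controlled fiberwise norm. In this section, $c$ and $C$ denote positive constants that depend only on $n$ and $v$.

Take $r_0$ from (A), and put $\Omega=B_{8r_0}(p)$. Let $\cE$ be the completion of $\Lip_c(\pi^{-1}(\Omega\setminus S))$ in the norm $\|\nabla\varphi\|_2$. For compactly supported $\varphi$, the function $|\varphi|_\pi$ lies in $\Lip_c(\Omega)$, and its gradient is bounded by $|\nabla\varphi|_\pi$. So \eqref{sob} gives, for all $\varphi\in\cE$,
\begin{equation}\label{poincare}
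|\varphi|_\pi\in W^{1,2}_0(\Omega),\qquad\|\varphi\|_2\le C\|\nabla\varphi\|_2.
\end{equation}

Fix $x\in B_{r_0}(p)\setminus S$ and a lift $\hat x$. Let $\epsilon>0$ be so small that $B_{100\tau\epsilon}(x)$ is an evenly covered subset of $B_{r_0}(p)\setminus S$, where $\tau$ is the constant in (B). The size of $\epsilon$ depends on $x$, but none of the constants below depends on $\epsilon$. By \eqref{poincare} and the Riesz representation theorem, there is $f\in\cE$ with
$$-\Delta f=\epsilon^{-n}\mathbf 1_{B_\epsilon(\hat x)}.$$
Thus the source lies on a single sheet. Testing with the negative part of $f$ shows that $f\ge0$.

\begin{lem}\label{potential}
The function $f$ is locally Lipschitz over $B_{5r_0}(p)\setminus S$, and\\
(1) $|f|_\pi\le C\max\{d(x,\cdot),\epsilon\}^{2-n}$ on $B_{6r_0}(p)$;\\
(2) $|\nabla f|_\pi\le Cd(x,\cdot)^{1-n}$ on $B_{5r_0}(p)\setminus B_{2\epsilon}(x)$;\\
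(3) $f\ge c\epsilon^{2-n}$ and $|\nabla f|\le C\epsilon^{1-n}$ on $B_{3\epsilon}(\hat x)$.
\end{lem}

\begin{proof}
Let $a=|f|_\pi$. By Lemma \ref{kato}, $\Delta a\ge-\epsilon^{-n}\mathbf 1_{B_\epsilon(x)}$ in $\Omega$. Since $a\in W_0^{1,2}(\Omega)$, we may test with $\min\{a,l\}$. This gives $\int|\nabla\min\{a,l\}|^2\le Cl$. By \eqref{sob},
$$\m(\{a\ge l\})\le Cl^{-n/(n-2)}\qquad\text{for all }l>0.$$
Integrating this bound, we get $\int_Ea\le C\m(E)^{2/n}$ for every measurable $E\subset\Omega$. So $(a)_{B_{2r}(y)}\le Cr^{2-n}$ whenever $B_{2r}(y)\subset\Omega$. For $y\in B_{6r_0}(p)$, apply (B) with $r=\max\{d(x,y)/8,\epsilon\}$. Either $B_{2r}(y)$ misses $B_\epsilon(x)$, or $r=\epsilon$ and the source contributes $\epsilon^{2-n}$. This proves (1).

The local Lipschitz property and the gradient bound in (3) now follow from (C). For (2), note that $f$ is harmonic over $\Omega\setminus\bar B_\epsilon(x)$. Apply \eqref{g2} at $y$ with $r=d(x,y)/32$, and use (1).

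Finally, let $\psi\in\Lip_c(B_\epsilon(\hat x))$ be a cut-off function as in (C), equal to $1$ on $B_{\epsilon/2}(\hat x)$. For a small $c$, the function $f-c\epsilon^{2-n}\psi$ is superharmonic. It is nonnegative outside the support of $\psi$, so it is nonnegative everywhere. Hence $f\ge c\epsilon^{2-n}$ on $B_{\epsilon/2}(\hat x)$. The weak Harnack inequality in (B) extends this bound to $B_{3\epsilon}(\hat x)$, with a smaller $c$.
\end{proof}

The next lemma carries the lower bound in (3) from the scale $\epsilon$ to a definite scale. It plays the role of Bishop's inequality on $\hat U$.

\begin{lem}\label{green}
There is $L=L(n,v)$ such that $b=(1+f)^{-1/(n-2)}$ satisfies $|\nabla b|\le L$ over $B_{5r_0}(p)\setminus S$.
\end{lem}

\begin{proof}
Put
$$F=1+f,\qquad q=(1+|\nabla f|^2)^{\frac{n-2}{2(n-1)}}.$$
By Lemma \ref{potential}, there is $A=A(n,v)\ge2n^3$ such that $q\le AF$ on $B_{3\epsilon}(\hat x)$ and over $B_{5r_0}(p)\setminus B_{4r_0}(p)$. Thus
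$$z=q-AF-AF^\sigma$$
is negative on these two sets. We show that $z\le0$ over all of $B_{5r_0}(p)\setminus S$.

Outside $\bar B_{2\epsilon}(\hat x)$ the function $F$ is harmonic. By Lemma \ref{refined}, we have there
$$\Delta z\ge h:=-(n-2)q+A\sigma(1-\sigma)F^{\sigma-2}|\nabla f|^2.$$
Where $z>0$, we have $q\ge F$ and $q\ge2$. Hence $|\nabla f|\ge1$, and
$$|\nabla f|^2\ge\tfrac12q^{\frac{2(n-1)}{n-2}}\ge\tfrac12q\,F^{\frac n{n-2}}.$$
Since $\sigma-2+\frac n{n-2}>0$, $F\ge1$ and $A\sigma(1-\sigma)\ge2(n-2)$, it follows that $h\ge0$ on $\{z>0\}$. Test with $\varphi\min\{z_+/t,1\}$, where $\varphi\ge0$, and let $t\to0$. This shows that $\Delta z_+\ge0$ in the same region. As $z_+$ vanishes on the two sets above, its extension by zero is subharmonic on $\hat U$.

We also have $z_+\le2|\nabla f|$. So $z_+\in L^2(\hat U)$, and $|z_+|_\pi$ is bounded outside $B_{2\epsilon}(x)$ by Lemma \ref{potential}(2). Take $\chi_j$ for the compact set $\bar B_{5r_0}(p)$. Take $0\le\psi\in\Lip_c(B_{5r_0}(p))$ equal to $1$ near $\bar B_{4r_0}(p)$. Lemma \ref{cacc}, with $\eta=\chi_j\psi$, gives
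$$\int\chi_j^2|\nabla z_+|_\pi^2\le4\int|\nabla\chi_j|^2|z_+|_\pi^2.$$
For large $j$, $\nabla\chi_j$ vanishes on $B_{2\epsilon}(x)$. So the right side tends to zero. Therefore $z_+$ is constant on $\hat U$, and hence zero.

We conclude that $q\le2AF$, so $|\nabla f|\le(2AF)^{(n-1)/(n-2)}$. This is the required bound on $|\nabla b|$.
\end{proof}

\begin{prop}\label{count}
There are $r_1>0$ and an integer $N$, depending only on $n$ and $v$, such that $|G(r_1,\hat y)|\le N$ for every $\hat y$ over $B_{r_1}(p)\setminus S$.
\end{prop}

\begin{proof}
Let $r_1=\min\{r_0/10,1/(20L)\}$ and $y=\pi(\hat y)$. Since $\m(B_{8r_0}(p))<v$, the space $X$ is not contained in $B_{8r_0}(p)$. So there is $x\notin S$ with $r_1<d(x,y)<2r_1$. By (E), it has a lift $\hat x$ with $\hat d(\hat x,\hat y)<2r_1$. Construct $f$ and $b$ at $\hat x$. By Lemma \ref{potential}(3), $b(\hat x)\le C\epsilon$. Choose $\epsilon$ so small that $b(\hat x)\le1/4$.

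If $\gamma\in G(r_1,\hat y)$, then $\hat x$ is joined to $\gamma\hat y$ by a path of length less than $3r_1$. This path lies over $B_{5r_0}(p)$. Lemma \ref{green} gives $b(\gamma\hat y)\le1/4+3Lr_1<1/2$, so $f(\gamma\hat y)\ge1$. The function $|f|_\pi$ is lower semicontinuous near $y$, so Lemma \ref{potential}(1) holds at the point $y$ itself. Since $\Gamma$ acts freely,
$$|G(r_1,\hat y)|\le|f|_\pi(y)^2\le Cr_1^{4-2n}.\qedhere$$
\end{proof}

A pseudo-group of bounded size closes up to a group at a smaller scale. This counting step is Anderson's \cite{And2}.

\begin{proof}[Proof of Theorem \ref{local}]
Let $\delta=r_1/(5N)$. Choose $\hat y$ over $B_\delta(p)\setminus S$, and put $G=G(5\delta,\hat y)$. The set $G$ is symmetric and contains the identity. By the triangle inequality,
$$\{1\}=G^0\subset G\subset G^2\subset\dots\subset G^N\subset G(r_1,\hat y).$$
The last set has at most $N$ elements, so $G^k=G^{k+1}$ for some $k<N$. Then $G^k$ is a group of order at most $N$.

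Let $\gamma\in\Gamma$ be represented by a loop in $B_\delta(p)\setminus S$. By Lemma \ref{chain}, there is a sequence $\hat y=\gamma_0\hat y,\dots,\gamma_l\hat y=\gamma\hat y$ with $\gamma_i^{-1}\gamma_{i+1}\in G$. Hence $\gamma\in G^k$.
\end{proof}

\begin{rem}\label{slice}
Theorem \ref{local} is a slice theorem for the $\Gamma$-action near the missing points. Let $V$ be a component of $\pi^{-1}(B_\delta(p)\setminus S)$. Its stabilizer $\Gamma_V$ is the image group in Theorem \ref{local}, so it is finite, and
$$\pi^{-1}(B_\delta(p)\setminus S)=\Gamma\times_{\Gamma_V}V,\qquad V/\Gamma_V=B_\delta(p)\setminus S.$$
Consequently, for any cover of $B_1(p)\setminus S$, each component over $B_\delta(p)\setminus S$ has at most $N$ sheets.
\end{rem}

\section{Construction of the branched cover}

Let $X$, $S$ and $\pi:\hat U\to X\setminus S$ be as in Theorem \ref{cover}. After rescaling, we may assume that $K\ge-(n-1)$. Let $Y$ be the completion of $(\hat U,\hat d)$. It is a length space, and $\pi$ extends to a $1$-Lipschitz map $Y\to X$. A Cauchy sequence whose image converges in $X\setminus S$ eventually stays in one sheet. Hence $Y\setminus\hat U=\pi^{-1}(S)$.

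\begin{lem}\label{proper}
The space $Y$ is proper, $\cH^n(Y\setminus\hat U)=0$, and the volume of balls in $Y$ grows at most exponentially. The map $\pi|_{\hat U}$ has bounded multiplicity on each bounded set.
\end{lem}

\begin{proof}
Since $X$ is compact, Remark \ref{slice} holds at all points with the same $\delta$ and $N$. A $\delta$-ball of $\hat U$ is path connected and lies over a $\delta$-ball of $X$. So a point of $X\setminus S$ has at most $N$ preimages in any ball $B_{\delta/2}(y)\subset Y$.

Let $t<\delta/20$ and $z\in X\setminus S$. By (E) and path lifting, every point of $Y$ over $B_t(z)$ is within $2t$ of a preimage of $z$. Therefore $\pi^{-1}(B_t(z))\cap B_{\delta/4}(y)$ is covered by at most $N$ balls of radius $3t$.

Apply this to finite covers of $X$ by small balls. It shows that the balls $B_{\delta/4}(y)$ are totally bounded, uniformly in $y$. Apply it to covers of $S$. It shows that $\cH^n(\pi^{-1}(S))=0$. In particular, $\cH^n(B_{\delta/4}(y))\le N\cH^n(X)$.

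Each ball of radius $\delta/4$ is now covered by a fixed number of balls of radius $\delta/8$. Since $Y$ is a length space, induction shows that a ball of radius $R$ is covered by at most $e^{C(R+1)}$ balls of radius $\delta/8$. The remaining claims follow.
\end{proof}

Take $\chi_j$ from Lemma \ref{cutoff}, with $A=X$, and denote its lift to $Y$ by the same symbol. Fix $y_0\in Y$, and let $\psi_R=\min\{1,(R-\hat d(y_0,\cdot))_+\}$. By Lemma \ref{proper}, $\chi_j\psi_R$ has compact support in $\hat U$, and
\begin{equation}\label{upcut}
\lim_{j\to\infty}\int_Y\psi_R^2|\nabla\chi_j|^2=0.
\end{equation}

\begin{lem}\label{sobolev}
We have $W^{1,2}(Y)=\{f\in W^{1,2}_\loc(\hat U)\mid f,|\nabla f|\in L^2\}$, and this is a Hilbert space. Each $f\in W^{1,2}(Y)$ with $|\nabla f|\le1$ has a $1$-Lipschitz representative.
\end{lem}

\begin{proof}
Minimal weak upper gradients are local, and $\hat U$ is open and of full measure. This gives the inclusion of $W^{1,2}(Y)$ in the right side, with the same norm. Conversely, let $f$ belong to the right side, and let $T_kf$ be its truncation at $\pm k$. Then $\chi_j\psi_RT_kf\in W^{1,2}(Y)$. By \eqref{upcut}, these functions converge to $f$ in norm as $j$, $R$ and $k$ tend to infinity, in this order. The norm is quadratic, since $\hat U$ is locally isomorphic to $X$.

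If $|\nabla f|\le1$, then $f$ is locally $1$-Lipschitz on $\hat U$ by (C). So it is $1$-Lipschitz for the length metric $\hat d$, and it extends to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
It remains to prove \eqref{BE} on $Y$. For fixed $\varphi$, both sides are continuous in the norm $\|f\|_{W^{1,2}}+\|\Delta f\|_{W^{1,2}}$. By the spectral theorem, we may assume that the spectral measure of $f$ for $-\Delta$ is supported in an interval $[0,\lambda]$, with $\lambda>0$.

Put $f_l=(2\lambda)^{-l}\Delta^lf$ for $l=0,1,2,\dots$. Then
$$\sum_l\|f_l\|^2_{W^{1,2}}<\infty,\qquad\Delta f_l=2\lambda f_{l+1}.$$
Regard $(f_l)$ as a single function on the cover $\hat U\times\{0,1,2,\dots\}$ of $X\setminus S$. It satisfies the hypotheses of Proposition \ref{gradient}, with $\Omega=X$ and $\Lambda=2\lambda$. Since $X$ is compact, $f$, $\Delta f$ and $|\nabla f|$ are bounded on $Y$.

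By (D), every bounded $\varphi\ge0$ in $W^{1,2}$ with compact support in $\hat U$ satisfies
\begin{equation}\label{bochnerY}
-\frac12\int\langle\nabla|\nabla f|^2,\nabla\varphi\rangle\ge\int\varphi\big(|\Hess f|^2+\langle\nabla f,\nabla\Delta f\rangle+K|\nabla f|^2\big).
\end{equation}
Take $\varphi=\eta^2$, with $\eta=\chi_j\psi_R$, and use $|\nabla|\nabla f|^2|\le2|\Hess f||\nabla f|$. We get
$$\int\eta^2|\Hess f|^2\le4\int|\nabla\eta|^2|\nabla f|^2+2\int\big(|\nabla f||\nabla\Delta f|+|K||\nabla f|^2\big).$$
Let $j\to\infty$, using \eqref{upcut} and the bound on $|\nabla f|$, and then let $R\to\infty$. This shows that $|\Hess f|\in L^2$. By Lemma \ref{sobolev}, $|\nabla f|^2\in W^{1,2}(Y)$.

Now let $\varphi$ be as in \eqref{BE}. Apply \eqref{bochnerY} to $\chi_j\psi_R\varphi$ and pass to the limit as in Lemma \ref{sobolev}. Thus \eqref{bochnerY} holds for $\varphi$. Its left side equals $\frac12\int|\nabla f|^2\Delta\varphi$, and $|\Hess f|^2\ge(\Delta f)^2/n$. This proves \eqref{BE}.
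\end{proof}

\section{Groupification and the proof of Corollary \ref{global}}

Now let $\hat U$ be the universal cover of $X\setminus S$. The group $\Gamma=\pi_1(X\setminus S)$ acts on $Y$ by isometries. The action is cocompact by (E), and it is properly discontinuous by Lemma \ref{proper}.

Let $D\ge\mathrm{diam}(X)$, and let $B$ be the open ball of radius $2D$ about a point $\hat x$ in the space $\hat U$. Then $B$ is path connected, and $\Gamma B=\hat U$ by (E). Consider the pseudo-group
$$G=\{\gamma\in\Gamma\mid\gamma B\cap B\ne\emptyset\}.$$
Let $\hat G$ be the group with generators $e_\gamma$, $\gamma\in G$, and relations $e_\gamma e_{\gamma'}=e_{\gamma\gamma'}$ whenever $\gamma,\gamma',\gamma\gamma'\in G$. This is the construction of \cite[Sections 4 and 5]{PanWang}; see also \cite{FY}. For a discrete action it recovers the original group. This is a theorem of Macbeath \cite{Mac}, and we include the short proof.

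\begin{lem}\label{groupify}
The homomorphism $\phi:\hat G\to\Gamma$, $e_\gamma\mapsto\gamma$, is an isomorphism.
\end{lem}

\begin{proof}
Give $\hat G$ the discrete topology. Let $\hat G\times_GB$ be the quotient of $\hat G\times B$ by
$$(ge_\gamma,y)\sim(g,\gamma y)\qquad\text{whenever }y,\gamma y\in B.$$
The relations of $\hat G$ make this an equivalence relation. The sets $[g,B]$ are open and connected, and $[g,B]$ meets $[ge_\gamma,B]$. So the quotient is connected.

Map it to $\hat U$ by $[g,y]\mapsto\phi(g)y$. Let $\alpha\in\Gamma$. If $\phi(g)y\in\alpha B$, then $\gamma=\alpha^{-1}\phi(g)$ lies in $G$, and $[g,y]=[ge_\gamma^{-1},\gamma y]$. So the preimage of $\alpha B$ is the union of the sets $[g,B]$ with $\phi(g)=\alpha$. These sets are disjoint, and each maps homeomorphically onto $\alpha B$. Thus $\hat G\times_GB$ is a connected cover of the simply connected space $\hat U$. It has exactly one sheet, so each $\phi^{-1}(\alpha)$ has exactly one element.
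\end{proof}

\begin{proof}[Proof of Corollary \ref{global}]
(1) By Theorem \ref{cover} and (A),
$$|\Gamma|\,\cH^n(X)=\cH^n(Y)\le\vol(\mathbb S^n).$$

(2) We follow \cite{CG}. By Theorem \ref{cover} and the splitting theorem \cite{Gig1}, $Y=\R^k\times Z$, where $Z$ contains no line. Isometries of $Y$ respect this splitting. So $Z$ has a cocompact isometry group, and having no line, it is compact. The action of $\Gamma$ on $\R^k$ therefore has finite kernel and discrete cocompact image. By Bieberbach's theorem, a finite index subgroup of $\Gamma$ is an extension of $\mathbb Z^k$ by a finite normal subgroup. Such a group is virtually abelian.

(3) Every $\gamma\in G$ moves $\hat x$ by less than $4D$. Every point of $X\setminus S$ has a preimage in $B$, and hence at least $|G|$ preimages in $B_{6D}(\hat x)$. By Theorem \ref{cover} and (A),
$$|G|\,\cH^n(X)\le\cH^n(B_{6D}(\hat x))\le V_{K,n}(6D).$$
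By Lemma \ref{groupify}, $\Gamma$ has a presentation with at most $V_{K,n}(6D)/v$ generators and with relators of length three. There are finitely many such presentations.
\end{proof}

\section{Proof of Theorem \ref{main}}

Let $X$ be as in \eqref{setting}. Part (1) follows by applying Theorem \ref{local} to the rescaled space $r^{-1}X$, with $S=\cS$. Indeed, $\dim\cS\le n-4$ by \cite{CN}. By volume convergence and the Bishop--Gromov inequality, the unit ball at $p$ in $r^{-1}X$ has volume at least $c(n)v$.

For part (2), we may move the base point and assume that $x=p$. Choose $s_i\to0$ such that $(X_i,p)=(s_i^{-1}X,p)$ converges to a tangent cone $(C,o)$. We recall from \cite{And1,CC1} that $C=C(Z)$ is a metric cone, and that it is again a limit of the form \eqref{setting}. Moreover, the convergence is $C^{1,\alpha}$ on its regular set $\cR_C$. In particular, any compact subset of $\cR_C$ has a neighborhood with embeddings $\Phi_i$ into the regular set of $X_i$, for $i$ large. These embeddings are compatible with the Gromov--Hausdorff approximations, and the pulled back metrics converge uniformly.

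\begin{lem}\label{cone}
We have $|\pi_1(\cR_C)|\le1/\Theta(p)$.
\end{lem}

\begin{proof}
If $o$ is regular, then $C=\R^n$ and there is nothing to prove. Otherwise $\cR_C=(0,\infty)\times(Z\setminus S_Z)$, where $S_Z$ is closed. The product $(0,\infty)\times S_Z$ has dimension at most $n-4$, so $S_Z$ is empty or has dimension at most $n-5$. By \cite{Ket,DPG}, $(Z,\cH^{n-1})$ is a compact $\RCD(n-2,n-1)$ space. Its volume is $\Theta(p)\vol(\mathbb S^{n-1})$. Now apply Corollary \ref{global}(1) to $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
By part (1), the image of $\pi_1(B_t(p)\cap\cR)$ in $\pi_1(B_r(p)\cap\cR)$ is finite for small $t$. Choose $t\in(0,r)$ for which its order $k$ is least. In the universal cover of $B_r(p)\cap\cR$, take a component $V$ over $B_t(p)\cap\cR$. Then $V$ has $k$ sheets. By the choice of $t$, it stays connected over $B_s(p)\cap\cR$ for every $s\le t$. We regard $V$ as a cover of a large ball in the regular set of $X_i$. From now on, balls about $p$ are taken in $X_i$.

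Suppose that $k>1/\Theta(p)$. Fix a small ball $B'\Subset\cR_C\cap B_{1/20}(o)$, and let $\eta>0$. By Lemma \ref{cutoff}, there is $\chi\in\Lip_c(\cR_C)$ with
$$0\le\chi\le1,\qquad\chi=1\text{ on }B',\qquad\int_{B_3(o)}|\nabla\chi|^2<\eta^2.$$
Let $W\subset\cR_C$ be a compact connected smooth domain whose interior contains the support of $\chi$. The group $\pi_1(W)$ is finitely generated, and by Lemma \ref{cone} the kernel of $\pi_1(W)\to\pi_1(\cR_C)$ has index less than $k$. So this kernel is finitely generated, and it dies in some larger compact domain $W'\subset\cR_C$. For large $i$, the embedding $\Phi_i$ is defined near $W'$. The monodromy of $V$ over $\Phi_i(W)$ then factors through a group of order less than $k$. Hence $V$ is disconnected over $\Phi_i(W)$.

Let $e$ be the indicator function of one component over $\Phi_i(W)$, and let $\bar e\in[1/k,1-1/k]$ be its mean on a fiber. Define $f$ on $V$ to be $(e-\bar e)\,\chi\circ\Phi_i^{-1}\circ\pi$ over $\Phi_i(W)$, and zero elsewhere. Then $f$ has zero sum on every fiber, and $|f|\ge1/k$ over $\Phi_i(B')$. In what follows, $L^2$-norms are taken over $B_2(p)$, and $C_2$ denotes constants independent of $\eta$ and of large $i$. We have $\|\nabla f\|_2\le C_2\eta$.

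Define $\cE$ as in Section 4, now for the part of $V$ over $B_2(p)$. The Sobolev inequality \eqref{sob} is scale invariant, so \eqref{poincare} holds for this space with a constant independent of large $i$. Let $h$ be the unique minimizer of $\|\nabla h\|_2$ in $f+\cE$. It is harmonic. Subtracting the fiberwise mean preserves $f+\cE$ and does not increase the energy. So $h$ also has zero sum on every fiber. By \eqref{poincare} and \eqref{g1},
$$\|h-f\|_2\le C_2\eta,\qquad|\nabla h|\le C_2\eta\quad\text{over }B_{1/2}(p).$$

Let $y\in\Phi_i(B')\subset B_{1/12}(p)$. Since $V$ is connected over $B_{1/12}(p)\cap\cR$, Lemma \ref{chain} applies to any two points of the fiber over $y$. After deleting repetitions, the sequence it gives has at most $k$ points. So the two points are joined by a path of length less than $k$ that lies over $B_{1/2}(p)$. Thus $h$ oscillates by at most $C_2\eta$ on the fiber. As its sum there is zero, $|h|\le C_2\eta$ over $\Phi_i(B')$.

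It follows that the $L^2$-norm of $f$ over $\Phi_i(B')$ is at most $C_2\eta$. On the other hand, $|f|\ge1/k$ there, and the volume of $\Phi_i(B')$ tends to that of $B'$. This is a contradiction when $\eta$ is small. Hence $k\le1/\Theta(p)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e, \emph{Bakry--\'Emery curvature-dimension condition and Riemannian Ricci curvature bounds}, Ann. Probab. 43 (2015).

\bibitem{AMS} L. Ambrosio, A. Mondino and G. Savar\'e, \emph{On the Bakry--\'Emery condition, the gradient estimates and the local-to-global property of $\RCD^*(K,N)$ metric measure spaces}, J. Geom. Anal. 26 (2016).

\bibitem{And1} M. T. Anderson, \emph{Convergence and rigidity of manifolds under Ricci curvature bounds}, Invent. Math. 102 (1990).

\bibitem{And2} M. T. Anderson, \emph{Short geodesics and gravitational instantons}, J. Differential Geom. 31 (1990).

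\bibitem{BB} A. Bj\"orn and J. Bj\"orn, \emph{Nonlinear potential theory on metric spaces}, EMS Tracts in Mathematics 17, 2011.

\bibitem{Braun} L. Braun, \emph{The local fundamental group of a Kawamata log terminal singularity is finite}, Invent. Math. 226 (2021).

\bibitem{CM} F. Cavalletti and E. Milman, \emph{The globalization theorem for the curvature-dimension condition}, Invent. Math. 226 (2021).

\bibitem{CC1} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. 46 (1997).

\bibitem{CC2} J. Cheeger and T. H. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. II}, J. Differential Geom. 54 (2000).

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. 6 (1971).

\bibitem{CN} J. Cheeger and A. Naber, \emph{Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

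\bibitem{Col} T. H. Colding, \emph{New monotonicity formulas for Ricci curvature and applications. I}, Acta Math. 209 (2012).

\bibitem{DPG} G. De Philippis and N. Gigli, \emph{Non-collapsed spaces with Ricci curvature bounded from below}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem{DS} S. Donaldson and S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).

\bibitem{EKS} M. Erbar, K. Kuwada and K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).

\bibitem{FY} K. Fukaya and T. Yamaguchi, \emph{The fundamental groups of almost nonnegatively curved manifolds}, Ann. of Math. 136 (1992).

\bibitem{Gig1} N. Gigli, \emph{The splitting theorem in non-smooth context}, arXiv:1302.5555.

\bibitem{Gig2} N. Gigli, \emph{Nonsmooth differential geometry: an approach tailored for spaces with Ricci curvature bounded from below}, Mem. Amer. Math. Soc. 251 (2018).

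\bibitem{HK} P. Haj{\l}asz and P. Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).

\bibitem{Han} B.-X. Han, \emph{Ricci tensor on $\RCD^*(K,N)$ spaces}, J. Geom. Anal. 28 (2018).

\bibitem{HP} R. Harvey and J. Polking, \emph{Removable singularities of solutions of linear partial differential equations}, Acta Math. 125 (1970).

\bibitem{HSU} H. Hess, R. Schrader and D. A. Uhlenbrock, \emph{Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds}, J. Differential Geom. 15 (1980).

\bibitem{Honda} S. Honda, \emph{Bakry--\'Emery conditions on almost smooth metric measure spaces}, Anal. Geom. Metr. Spaces 6 (2018).

\bibitem{HS} S. Honda and S. Sun, \emph{From almost smooth spaces to RCD spaces}, preprint.

\bibitem{Jiang} R. Jiang, \emph{Cheeger-harmonic functions in metric measure spaces revisited}, J. Funct. Anal. 266 (2014).

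\bibitem{KM} V. Kapovitch and A. Mondino, \emph{On the topology and the boundary of $N$-dimensional $\RCD(K,N)$ spaces}, Geom. Topol. 25 (2021).

\bibitem{Ket} C. Ketterer, \emph{Cones over metric measure spaces and the maximal diameter theorem}, J. Math. Pures Appl. 103 (2015).

\bibitem{Li} Z. Li, \emph{The globalization theorem for $\mathrm{CD}(K,N)$ on locally finite spaces}, Ann. Mat. Pura Appl. 203 (2024).

\bibitem{Mac} A. M. Macbeath, \emph{Groups of homeomorphisms of a simply connected space}, Ann. of Math. 79 (1964).

\bibitem{MN} A. Mondino and A. Naber, \emph{Structure theory of metric measure spaces with lower Ricci curvature bounds}, J. Eur. Math. Soc. 21 (2019).

\bibitem{PanWang} J. Pan and J. Wang, \emph{Some topological results of Ricci limit spaces}, Trans. Amer. Math. Soc. 375 (2022).

\bibitem{PanWei} J. Pan and G. Wei, \emph{Semi-local simple connectedness of non-collapsing Ricci limit spaces}, J. Eur. Math. Soc. 24 (2022).

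\bibitem{Raj} T. Rajala, \emph{Local Poincar\'e inequalities from stable curvature conditions on metric spaces}, Calc. Var. Partial Differential Equations 44 (2012).

\bibitem{Sav} G. Savar\'e, \emph{Self-improvement of the Bakry--\'Emery condition and Wasserstein contraction of the heat flow in $\RCD(K,\infty)$ metric measure spaces}, Discrete Contin. Dyn. Syst. 34 (2014).

\bibitem{SW} E. M. Stein and G. Weiss, \emph{On the theory of harmonic functions of several variables. I}, Acta Math. 103 (1960).

\bibitem{SWZ} S. Sun, J. Wang and J. Zhang, \emph{On the local topology of non-collapsed Ricci bounded limit spaces}, arXiv:2505.02630.

\bibitem{Wang1} J. Wang, \emph{Ricci limit spaces are semi-locally simply connected}, J. Differential Geom. 128 (2024).

\bibitem{Wang2} J. Wang, \emph{$\RCD^*(K,N)$ spaces are semi-locally simply connected}, J. Reine Angew. Math. 806 (2024).

\bibitem{XZ} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021).

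\bibitem{Yau} S.-T. Yau, \emph{Harmonic functions on complete Riemannian manifolds}, Comm. Pure Appl. Math. 28 (1975).

\end{thebibliography}

\end{document}
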